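# Zippin's embedding theorem fails for spaces without ℓ₁ and holds for superreflexive spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a separable Banach space not containing $\ell_1$, all of whose superspaces with the approximation property contain $\ell_1$. We also show that the class of separable spaces not containing $\ell_1$ is not strongly bounded. This answers two problems posed by Dodos. It also shows that quotients cannot be replaced by subspaces in the uniform factorization theorem of Beanland and Causey, even for super Rosenthal operators. In the positive direction, we prove that every separable superreflexive space embeds into a superreflexive space with a Schauder basis.

## 1. Introduction

All Banach spaces are real, and embeddings are isomorphic embeddings. A space is *$\ell_1$-free* if $\ell_1$ does not embed into it. A space has the *compact approximation property* (CAP) if its identity is a limit of compact operators, uniformly on compact sets. No norm bound is required, so every space with a basis, or with the approximation property, has the CAP.

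For an operator $A:X\to Y$ and $c>0$, let $\mathcal T(A,c)$ be the tree of finite sequences $(x_i)$ in $B_X$, including the empty one, such that
$$\Big\|\sum a_iAx_i\Big\|\ge c\sum|a_i|\quad\text{for all scalars }a_i.$$
The derived trees $\mathcal T^\xi$ are obtained by repeatedly deleting maximal nodes, and $o(\mathcal T)$ is the least $\xi$ with $\mathcal T^\xi=\emptyset$. Bourgain's $\ell_1$-index is $I(A)=\sup_c o(\mathcal T(A,c))$, and $I(X)=I(\mathrm{Id}_X)$. The operator $A$ is *super Rosenthal* if $I(A)\le\omega$, that is, if each $\mathcal T(A,c)$ has finite height.

A class $\mathcal C$ of separable spaces is *strongly bounded* [AD] if, for every analytic $\mathcal A\subset\mathcal C$, some member of $\mathcal C$ contains a copy of every member of $\mathcal A$. Analyticity refers to Bossard's coding of separable spaces [B].

### Previous results

Zippin [Z] proved that every separable reflexive space embeds into a reflexive space with a basis, and that every space with separable dual embeds into a space with a shrinking basis. Schlumprecht [S] showed that this can be done without increasing the Szlenk index. Using a parametrized form of Zippin's theorem, Dodos and Ferenczi [DF] proved that both classes are strongly bounded. Dodos [D1] proved that the class of separable spaces not containing $E$ is strongly bounded when $E=c_0$ or $E=\ell_p$, $1<p<\infty$.

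The case of $\ell_1$ was left open. Dodos [D2] proved that the members of an analytic family of $\ell_1$-free spaces are *quotients* of a single separable $\ell_1$-free space. He asked the following [D2, Problems 1 and 3].

* Does every separable $\ell_1$-free space embed into an $\ell_1$-free space with a basis?
* Is the class of separable $\ell_1$-free spaces strongly bounded?

The same gap appears in the work of Beanland and Causey [BC, Theorem C] on operators with separable range. For each countable bound on the relevant index, the weakly compact operators factor through *subspaces* of one separable reflexive space. The Rosenthal operators are only shown to factor through *quotients* of one separable $\ell_1$-free space.

For separable superreflexive spaces, Odell and Schlumprecht [OS] obtained embeddings into reflexive spaces with a finite-dimensional decomposition satisfying upper and lower power-type estimates. This result and [S] control the asymptotic structure of the larger space, but do not assert that it is superreflexive.

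### New results

Both of Dodos's questions have negative answers.

**Theorem A.** *There are separable $\ell_1$-free spaces $X_\alpha$, $\alpha\in\{0,1\}^{\mathbb N}$, with $I(X_\alpha)\le\omega^2$, such that:*

1. *Every Banach space with the CAP that contains a copy of some $X_\alpha$ contains $\ell_1$.*
2. *Every separable Banach space that contains a copy of $X_\alpha$ for uncountably many $\alpha$ contains $\ell_1$.*

*In particular, the class of separable $\ell_1$-free spaces is not strongly bounded.*

For operators, the obstruction already occurs at index $\omega$.

**Theorem B.** *There is no separable $\ell_1$-free space $Z$ such that every super Rosenthal operator between separable spaces factors through a subspace of $Z$. Moreover, some super Rosenthal operator between separable spaces factors through no subspace of any $\ell_1$-free space with the CAP.*

By an independent argument we prove the superreflexive form of Zippin's theorem.

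**Theorem C.** *Every separable superreflexive space embeds into a superreflexive space with a Schauder basis.*

### Method

We construct many foliations of a Cantor set and a family of continuous functions adapted to them. Any $N$ of these functions take only polynomially many joint values. Interpolation as in [DFJP] therefore produces an $\ell_1$-free space.

On the other hand, averaging these functions over the leaves through a point nearly gives the difference of the indicators of two neighbourhoods of that point. In an $\ell_1$-free superspace, Rosenthal's theorem gives a compactness property on each leaf. Together these facts force a sequence of normalized traces to converge in the projective norm, and the limit contradicts the CAP.

The trace method is Enflo's [E2]. Its combination with partitions of a Cantor set is in the spirit of Szankowski [Sz]. We use Rosenthal's theorem [R] in the following form: every bounded sequence in an $\ell_1$-free space has a weakly Cauchy subsequence.

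## 2. Tubes in a Cantor set

Let $\mathbb F_n$ be the field with $8^n$ elements, and put
$$K=\prod_{n\ge1}\big(\{-1,1\}\times\mathbb F_n\times\mathbb F_n^2\big).$$
Denote the coordinate functions by $(r_n,y_n,z_n)$, and let $\mu$ be the product of the uniform probability measures.

For $n\ge 0$, an *$n$-cylinder* is a set obtained by prescribing the first $n$ triples. Let $\mathcal C_n$ be the set of $n$-cylinders, and let $[k]_n$ be the one containing $k$. A set or function is *$n$-measurable* if it depends only on the first $n$ triples.

Put $\Theta=\{0,1\}^3$. For each $n\ge1$ fix the following objects.

* An injection $\{-1,1\}^n\to\mathbb F_n$. Let $x_n(k)$ be the image of $(r_1(k),\dots,r_n(k))$.
* An injection $s_n:\Theta^{n-1}\to\mathbb F_n$. For a longer word $\theta$, write $s_n(\theta)=s_n(\theta|(n-1))$.
* Pairwise distinct polynomials $P_{n,\vartheta,a}$ over $\mathbb F_n$, indexed by $(\vartheta,a)\in\Theta\times\mathbb F_{n+1}^2$, of degree at most $5$ and with zero constant term. They exist because $8^{2n+3}\le8^{5n}$.

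A *tube* of level $|e|=n\ge0$ is a tuple
$$e=(\theta_1,\dots,\theta_n;\ a_1,\dots,a_{n+1};\ b_1,\dots,b_n),\qquad \theta_i\in\Theta,\quad a_i\in\mathbb F_i^2,\quad b_i\in\mathbb F_i.$$
Its *direction* is $\theta=(\theta_1,\dots,\theta_n)$. Truncation defines a tube $e|l$ of level $l$ for each $l\le n$, and so orders the tubes as a forest. Consider the equations
$$z_i=a_i+s_i(\theta)\cdot(x_i,y_i),\tag{$A_i$}$$
$$y_i=b_i+P_{i,\theta_i,a_{i+1}}(x_i).\tag{$B_i$}$$
Define
$$S(e)=\{k\in K:(A_i)\text{ and }(B_i)\text{ hold for all }1\le i\le n\},$$
$$L(e)=\{k\in S(e):(A_{n+1})\text{ holds}\},\qquad D(e)=S(e)\setminus L(e).$$

The set $S(e)$ is $n$-measurable. Since $x_n$ determines $r_1,\dots,r_n$, the $n$-cylinder of a point of $S(e)$ is determined by $x_n$. Likewise $L(e)$ is $(n+1)$-measurable, and the $(n+1)$-cylinder of a point of $L(e)$ is determined by $(x_{n+1},y_{n+1})$. We have
$$S(e|0)\supset L(e|0)\supset S(e|1)\supset L(e|1)\supset\dots\supset S(e)\supset L(e).\tag{1}$$
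In particular, the sets $D(e|l)$, $l\le n$, are pairwise disjoint.

Fix an infinite direction $\theta\in\Theta^{\mathbb N}$. For each $k\in K$, the equations $(A_i),(B_i)$, $i\ge1$, determine a unique sequence
$$\lambda^\theta(k)=(a_i,b_i)_{i\ge 1}\in\Lambda:=\prod_{i\ge1}(\mathbb F_i^2\times\mathbb F_i).$$
The fibres of $\lambda^\theta$ are the leaves of direction $\theta$. Write $r=(r_i)_{i\ge1}$.

**Lemma 1.**

(a) *The map $(r,\lambda^\theta):K\to\{-1,1\}^{\mathbb N}\times\Lambda$ is a homeomorphism carrying $\mu$ to the product of the uniform measures. For each $n$, the sets $L(e)$ with $e$ of direction $\theta|n$ partition $K$, and membership in them depends only on $\lambda^\theta$.*

(b) *If $d\ne e$ have level $n$, then $L(d)\cap L(e)$ is empty or a single $(n+1)$-cylinder.*

(c) *If $d\ne e$ have level $n$, then $S(d)\cap S(e)$ is a union of at most five $n$-cylinders.*

*Proof.* (a) First replace every $z_i$ by $a_i$. For fixed $(r,y)$ this is a translation of $\prod\mathbb F_i^2$. Then replace every $y_i$ by $b_i$. For fixed $(r,a)$ this is a translation of $\prod\mathbb F_i$. Both steps are homeomorphisms, and they preserve the product measure by Fubini's theorem. In the new coordinates, $L(e)$ is obtained by prescribing $a_1,\dots,a_{n+1},b_1,\dots,b_n$.

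(b) If the directions agree, the sets are disjoint by (a). Otherwise the two values of $s_{n+1}$ differ. Subtracting the two equations $(A_{n+1})$ then determines $(x_{n+1},y_{n+1})$.

(c) This is trivial for $n=0$. If $d|(n-1)\ne e|(n-1)$, use (1) and (b). Otherwise the triples $(\theta_n,a_{n+1},b_n)$ of $d$ and $e$ differ. The right-hand sides of the two equations $(B_n)$ are then distinct polynomials of degree at most $5$. They agree for at most five values of $x_n$. ∎

Let $e_n(\theta,k)$ be the unique tube $e$ of direction $\theta|n$ with $k\in L(e)$. Note that $e_n(\theta,k)|l=e_l(\theta,k)$ for $l\le n$.

## 3. A family of functions with few joint values

Write $\theta_i=(\theta_i^1,\theta_i^2,\theta_i^3)$. The first bits will distinguish the spaces $X_\alpha$, the second will select a sign function, and the third will be chosen at random.

For a tube $e$ with $|e|\ge1$ and direction $\theta$, put
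$$\nu(e)=\max\big(\{1\}\cup\{i\le|e|:\theta_i^2=1\}\big),$$
$$f_e=r_{\nu(e)}\sum_{l=\nu(e)}^{|e|}\mathbf 1_{D(e|l)},\qquad g_e=r_{\nu(e)}\mathbf 1_{L(e)}.$$
These are continuous functions with values in $\{-1,0,1\}$. Observe that
$$\nu(e|l)=\nu(e)\qquad\text{for }\nu(e)\le l\le|e|.\tag{2}$$

For $\alpha\in\{0,1\}^{\mathbb N}$, let $\mathcal G_\alpha$ consist of the tubes, of any level $m\ge1$, whose direction satisfies $\theta_i^1=\alpha_i$ for $i<m$ and $\theta_m^1\ne\alpha_m$. Distinct members of $\mathcal G_\alpha$ are incomparable. Set
$$\mathcal F_\alpha=\{\mathbf 1_t:t\text{ a cylinder}\}\cup\{f_e:|e|\ge1\}\cup\{g_e:e\in\mathcal G_\alpha\}.$$

**Lemma 2.** *There is an absolute constant $C$ such that, for all $\alpha$ and all $h_1,\dots,h_N\in\mathcal F_\alpha$, the map $k\mapsto(h_i(k))_{i\le N}$ takes at most $CN^{12}$ values.*

*Proof.* It suffices to treat the three kinds of functions separately and multiply the bounds. Any two cylinders are nested or disjoint, so $N$ cylinder indicators have at most $N+1$ joint values.

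Let $e^1,\dots,e^N$ be distinct tubes of positive level, and let $\mathcal D$ be the set of all their truncations.

*Step 1: a small set that meets all overlaps.* We construct a nonempty set $\Pi\subset K$, with $|\Pi|\le3N^2$, having the following property. If $d\ne d'$ in $\mathcal D$ have the same level $n$, then $\Pi$ meets every $n$-cylinder in $S(d)\cap S(d')$ and every $(n+1)$-cylinder in $L(d)\cap L(d')$.

For each incomparable pair $e^i,e^j$, let $n_0$ be the first level at which their truncations differ. Choose a point in each of the at most five $n_0$-cylinders of $S(e^i|n_0)\cap S(e^j|n_0)$. The sets
$$L(e^i|n)\cap L(e^j|n),\qquad n_0\le n\le\min(|e^i|,|e^j|),$$
decrease, and each is empty or a single $(n+1)$-cylinder. Choose a point in the last nonempty one, if there is one. For $n>n_0$, the set $S(e^i|n)\cap S(e^j|n)$ is empty or equals the $n$-cylinder $L(e^i|(n-1))\cap L(e^j|(n-1))$, so it needs no further point. Thus six points per pair suffice. Add one point to make $\Pi$ nonempty.

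Our functions are locally constant and $K$ has no isolated points. We therefore need only count their values at points $k\notin\Pi$. For such $k$, let $l\ge0$ be the largest integer such that $[k]_l$ meets $\Pi$, and choose $p\in[k]_l\cap\Pi$. The property of $\Pi$ gives:

(∗) For each $n\ge l$, at most one $d\in\mathcal D$ of level $n$ has $k\in L(d)$. For each $n>l$, at most one $d\in\mathcal D$ of level $n$ has $k\in S(d)$.

*Step 2: the functions $g_e$.* Suppose that all $e^i$ belong to $\mathcal G_\alpha$. If $|e^i|<l$, then $g_{e^i}(k)=g_{e^i}(p)$. By (1), (∗) and incomparability, at most one index $i$ with $|e^i|\ge l$ has $g_{e^i}(k)\ne0$. The set $\{i:|e^i|<l\}$ has at most $N+1$ possibilities. So there are at most $3N^2(N+1)(2N+1)=O(N^4)$ joint values.

*Step 3: the functions $f_e$.* Put $\sigma_i=\{e^i|n:\nu(e^i)\le n\le|e^i|\}$. For $d\in\mathcal D$, let $\chi_d\in\{0,1\}^N$ be the indicator of $\{i:d\in\sigma_i\}$. In the sums below, $d$ ranges over the members of $\mathcal D$ of positive level. By (2),
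$$(f_{e^i}(k))_{i\le N}=\sum_d r_{\nu(d)}(k)\,\mathbf 1_{D(d)}(k)\,\chi_d.$$
We split this sum according to the level of $d$.

* The terms with $|d|<l$ are unchanged when $k$ is replaced by $p$.
* If $|d|=l$, write $\mathbf 1_{D(d)}=\mathbf 1_{S(d)}-\mathbf 1_{L(d)}$. The function $r_{\nu(d)}\mathbf 1_{S(d)}$ has the same value at $k$ and $p$. By (∗), $k\in L(d)$ for at most one such $d$.
* At most one term with $|d|>l$ is nonzero. Indeed, suppose that $k\in D(d)\cap D(d')$ and $l<|d|\le|d'|$. By (1) and (∗), $d$ is a truncation of $d'$. The sets $D(\cdot)$ are disjoint along a chain, so $d=d'$.

Consequently
$$(f_{e^i}(k))_{i\le N}=v(p,l)+\varepsilon\chi_d+\varepsilon'\chi_{d'}\tag{3}$$
for some $d,d'\in\mathcal D$ and $\varepsilon,\varepsilon'\in\{-1,0,1\}$, where
$$v(p,l)=\sum_{|d|<l}r_{\nu(d)}(p)\mathbf 1_{D(d)}(p)\chi_d+\sum_{|d|=l}r_{\nu(d)}(p)\mathbf 1_{S(d)}(p)\chi_d.$$

Fix $p$. The $i$-th coordinate of $v(p,l)$ is zero for $l<\nu(e^i)$. For $l\ge\nu(e^i)$, it is $r_{\nu(e^i)}(p)$ times the value at $p$ of the indicator of
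$$\bigcup_{d\in\sigma_i,\ |d|<l}D(d)\ \cup\bigcup_{d\in\sigma_i,\ |d|=l}S(d).$$
By (1), this set decreases as $l\ge\nu(e^i)$ increases. So each coordinate of $v(p,l)$ changes at most twice as $l$ runs through $0,1,2,\dots$. Hence $v(p,\cdot)$ takes at most $2N+1$ values.

Similarly, for fixed $i,j$, the set of $n$ with $e^j|n\in\sigma_i$ is an interval. Thus $n\mapsto\chi_{e^j|n}$ takes at most $2N+1$ values, and there are at most $N(2N+1)$ distinct vectors $\chi_d$. The number of vectors (3) is therefore at most
$$3N^2(2N+1)\big(3N(2N+1)\big)^2=O(N^7).$$
Multiplying the three bounds proves the lemma. ∎

Let $W_\alpha\subset B_{C(K)}$ be the absolutely convex hull of $\mathcal F_\alpha$. For independent random signs $\varepsilon_i$ and any $M$ vectors $v\in[-1,1]^N$, the standard subgaussian bound is
$$\mathbb E\max_v\Big|\sum_i\varepsilon_iv_i\Big|\le\sqrt{2N\log(2M)}.$$
Lemma 2 therefore gives an absolute constant $C'$ such that
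$$\mathbb E\Big\|\sum_{i=1}^N\varepsilon_iw_i\Big\|_\infty\le C'\sqrt{N\log(N+1)}\tag{4}$$
for $w_1,\dots,w_N\in\mathcal F_\alpha$. The left side is even and convex in each $w_i$, so (4) holds for all $w_1,\dots,w_N\in W_\alpha$.

## 4. The spaces

From now on, the only coordinate functions of $K$ that we use are the $r_n$.

For an integer $q\ge1$, let $|\cdot|_q$ be the Minkowski functional of $2^qW_\alpha+2^{-q}B_{C(K)}$. It is an equivalent norm on $C(K)$. Following [DFJP], define
$$X_\alpha=\Big\{x\in C(K):\ \|x\|:=\Big(\sum_{q\ge1}|x|_q^2\Big)^{1/2}<\infty\Big\}.$$
This is the diagonal of the $\ell_2$-sum of the spaces $(C(K),|\cdot|_q)$. Hence it is a separable Banach space, and the inclusion $j_\alpha:X_\alpha\to C(K)$ is bounded.

For $w\in W_\alpha$ we have $|w|_q\le\min(2^{-q},2^q\|w\|_\infty)$. Summing geometric series gives
$$\|w\|\le\min\big(1,\ 2\|w\|_\infty^{1/2}\big)\qquad(w\in W_\alpha).\tag{5}$$

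The next argument is a form of the gliding hump in [BC, Section 5].

**Proposition 3.** *The operator $j_\alpha$ is super Rosenthal, and $I(X_\alpha)\le\omega^2$. In particular, $X_\alpha$ is $\ell_1$-free.*

*Proof.* For every $q$ we have $B_{X_\alpha}\subset2^{q+1}W_\alpha+2^{1-q}B_{C(K)}$. Together with (4), this gives:

(∗∗) For every $\delta>0$ there is $N$ such that any $x_1,\dots,x_N\in B_{X_\alpha}$ have a signed average $N^{-1}\sum\pm x_i$ of supremum norm less than $\delta$.

Thus $j_\alpha$ is super Rosenthal.

Let $\mathcal T=\mathcal T(\mathrm{Id}_{X_\alpha},c)$. By induction on $\xi$, each $\mathcal T^\xi$ is stable under replacing a string of consecutive terms by one of its signed averages. Suppose that $o(\mathcal T)>\omega^2$, and choose $M$ with $M^{-1/2}<c/2$. We construct vectors $u_1,\dots,u_M$ and integers $0=q_0<q_1<\dots<q_M$ such that $(u_1,\dots,u_i)\in\mathcal T^{\omega(M-i)}$ and
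$$\sum_{q\le q_{i-1}}|u_i|_q^2<(c/4)^2,\qquad\sum_{q>q_i}|u_i|_q^2<(c/4)^2.$$

The node $(u_1,\dots,u_{i-1})\in\mathcal T^{\omega(M-i+1)}$ has arbitrarily long extensions in $\mathcal T^{\omega(M-i)}$. By (∗∗), a signed average $u_i$ of the new terms can be chosen with supremum norm small enough for the first inequality. We then choose $q_i$ to satisfy the second.

In the $\ell_2$-sum, the parts of the $u_i$ on the intervals $(q_{i-1},q_i]$ are disjointly supported and have norm at most one. Hence
$$\Big\|M^{-1}\sum_{i\le M} u_i\Big\|\le c/2+M^{-1/2}<c.$$
This contradicts $(u_1,\dots,u_M)\in\mathcal T$. ∎

## 5. The trace estimate

Throughout this section, $Z$ is an $\ell_1$-free Banach space and $U:Z\to L_\infty(\mu)$ is a bounded operator. Define $V:L_1(\mu)\to Z^*$ by
$$(Vh)(z)=\int h\,Uz\,d\mu.$$
For $\theta\in\Theta^{\mathbb N}$ and $1\le n\le m$, put
$$\Delta_{n,m}(\theta)=\sum_{e\text{ of direction }\theta|m}\big\|V(r_n\mathbf 1_{L(e)})\big\|.$$
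By Lemma 1(a), $\Delta_{n,m}(\theta)\le\|U\|$. The next lemma is the only place where we use that $Z$ is $\ell_1$-free.

**Lemma 4.** *For every $\theta\in\Theta^{\mathbb N}$, $\ \lim_{n\to\infty}\sup_{m\ge n}\Delta_{n,m}(\theta)=0$.*

*Proof.* Only countably many functionals occur. Restricting to a separable subspace that norms all of them, we may assume that $Z$ is separable.

There are then functionals $\varphi_k\in\|U\|B_{Z^*}$, $k\in K$, such that $k\mapsto\varphi_k(z)$ is a Borel representative of $Uz$ for every $z\in Z$. To see this, choose Borel representatives on a countable dense $\mathbb Q$-linear subspace. Outside one Borel null set, evaluation at $k$ is $\mathbb Q$-linear and bounded by $\|U\|$, so it extends by continuity. On that null set put $\varphi_k=0$.

Identify $K$ with $\{-1,1\}^{\mathbb N}\times\Lambda$ using Lemma 1(a). For $\lambda\in\Lambda$ define
$$R_\lambda:Z\to L_2(\{-1,1\}^{\mathbb N}),\qquad(R_\lambda z)(r)=\varphi_{(r,\lambda)}(z).$$
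The image of a weakly Cauchy sequence is uniformly bounded and converges pointwise, so it converges in $L_2$. By Rosenthal's theorem, $R_\lambda$ is compact. Since $(r_n)$ is orthonormal,
$$\psi_n(\lambda):=\|R_\lambda^*r_n\|\longrightarrow0.$$
The functions $\psi_n$ are bounded by $\|U\|$, and they are Borel because $Z$ is separable.

For $e$ of direction $\theta|m$ we have $L(e)=\{-1,1\}^{\mathbb N}\times\Lambda_e$, and the sets $\Lambda_e$ partition $\Lambda$. Fubini's theorem gives $\|V(r_n\mathbf 1_{L(e)})\|\le\int_{\Lambda_e}\psi_n$. Therefore $\Delta_{n,m}(\theta)\le\int_\Lambda\psi_n$, which tends to $0$ by dominated convergence. ∎

Let $\|\cdot\|_{\pi,\alpha}$ denote the projective norm on $Z^*\otimes X_\alpha$. A locally constant map $H:K\to X_\alpha$ can be written as $H(k)=\sum_ih_i(k)x_i$, a finite sum with locally constant scalar functions $h_i$. Put $\tau(H)=\sum_iVh_i\otimes x_i$. This is well defined and linear in $H$. Taking the $h_i$ to be the indicators of a partition shows that
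$$\|\tau(H)\|_{\pi,\alpha}\le\|U\|\max_k\|H(k)\|_{X_\alpha}.\tag{6}$$
Define
$$\beta_n=\tau\big(k\mapsto\mathbf 1_{[k]_n}\big)=\sum_{t\in\mathcal C_n}V\mathbf 1_t\otimes\mathbf 1_t.$$
This tensor belongs to $Z^*\otimes X_\alpha$ for every $\alpha$.

**Proposition 5.** *Let $\gamma\in\{0,1\}^{\mathbb N}$ and $1\le n_1\le m_1<n_2\le m_2<\cdots$. There are numbers $\eta_j\to0$ such that, for every $j$:*

(a) *$\|\beta_{n_j}-\beta_{m_j+1}\|_{\pi,\alpha}\le\eta_j$ for every $\alpha$;*

(b) *$\|\beta_{m_j+1}\|_{\pi,\alpha}\le\eta_j$ whenever the first coordinate at which $\alpha$ and $\gamma$ differ is $m_j$.*

*Proof.* Choose a random direction $\theta\in\Theta^{\mathbb N}$ as follows. Let $\theta_i^1=\gamma_i$. Let $\theta_i^2=1$ exactly when $i\in\{n_1,n_2,\dots\}$. Let the $\theta_i^3$ be independent fair bits.

Fix $k\in K$ and $l\ge0$. The $2^l$ equally likely values of $\theta|l$ give distinct tubes $e_l(\theta,k)$. By Lemma 1(b), any two of the corresponding sets $L(e_l(\theta,k))$ intersect exactly in $[k]_{l+1}$. Hence
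$$\mathbb P\big(k'\in L(e_l(\theta,k))\big)\le2^{-l}\qquad\text{for every }k'\notin[k]_{l+1}.\tag{7}$$

Fix $j$, and write $n=n_j$ and $m=m_j$. Every tube $e$ of direction $\theta|m$ has $\nu(e)=n$. Under the hypothesis of (b), it also belongs to $\mathcal G_\alpha$. Define locally constant maps $K\to C(K)$ by
$$\Phi(k)=r_n(k)\,\mathbb E f_{e_m(\theta,k)},\qquad\Psi(k)=r_n(k)\,\mathbb E g_{e_m(\theta,k)}.$$
The expectations are finite averages. So $\Phi$ takes values in $W_\alpha$ for every $\alpha$, and $\Psi$ does so under the hypothesis of (b). We claim that
$$\big\|\Phi(k)-(\mathbf 1_{[k]_n}-\mathbf 1_{[k]_{m+1}})\big\|_\infty\le2^{1-n},\qquad\big\|\Psi(k)-\mathbf 1_{[k]_{m+1}}\big\|_\infty\le2^{1-n}.\tag{8}$$

Write $e_l=e_l(\theta,k)$. To prove the first inequality, evaluate at a point $k'$ and distinguish three cases.

* Suppose $k'\notin[k]_n$. The function $f_{e_m}$ is supported in $S(e_n)\subset L(e_{n-1})$. By (7), $|\Phi(k)(k')|\le2^{1-n}$.
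* Suppose $k'\in[k]_l\setminus[k]_{l+1}$ with $n\le l\le m$. Then $r_n(k')=r_n(k)$, so $r_n(k)f_{e_m}(k')\in\{0,1\}$. Also $k'\in S(e_l)$, since this set is $l$-measurable and contains $k$. By (7), $k'\in D(e_l)$ with probability at least $1-2^{-l}$. Thus $|\Phi(k)(k')-1|\le2^{-l}$.
* Suppose $k'\in[k]_{m+1}$. Then $k'\in L(e_m)$, so $f_{e_m}(k')=0$.

For the second inequality, $\Psi(k)$ equals $1$ on $[k]_{m+1}$, and by (7) it has modulus at most $2^{-m}$ elsewhere. This proves (8).

The first difference in (8) lies in $3W_\alpha$. So does the second under the hypothesis of (b). By (5), their norms in $X_\alpha$ are then at most $5\cdot2^{-n/2}$.

On the other hand,
$$\tau(\Phi)=\mathbb E\sum_{e\text{ of direction }\theta|m}V(r_n\mathbf 1_{L(e)})\otimes f_e.$$
Since $\|f_e\|\le1$, we get $\|\tau(\Phi)\|_{\pi,\alpha}\le\mathbb E\Delta_{n,m}(\theta)$. Under the hypothesis of (b), the same bound holds for $\tau(\Psi)$. By (6), both assertions hold with
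$$\eta_j=\mathbb E\Delta_{n_j,m_j}(\theta)+5\|U\|2^{-n_j/2}.$$
The law of $\theta$ does not depend on $j$. Thus $\eta_j\to0$ by Lemma 4 and dominated convergence. ∎

## 6. Proofs of Theorems A and B

Both theorems follow from one statement about the operators $j_\alpha$.

**Theorem 6.** *Let $Z$ be $\ell_1$-free, and let $A(Z)$ be the set of $\alpha$ such that $j_\alpha$ factors through a subspace of $Z$.*

1. *If $Z$ has the CAP, then $A(Z)$ is empty.*
2. *If $Z$ is separable, then $A(Z)$ is countable.*

*Proof.* The space $L_\infty(\mu)$ is injective, so operators into it extend from subspaces of $Z$ to $Z$. For each $\alpha\in A(Z)$ we therefore have bounded operators
$$J_\alpha:X_\alpha\to Z,\qquad U_\alpha:Z\to L_\infty(\mu),\qquad U_\alpha J_\alpha x=x\ \text{ a.e.}$$
If $V$ is associated with $U_\alpha$ as in Section 5, then for every $n$,
$$\sum_{t\in\mathcal C_n}(V\mathbf 1_t)(J_\alpha\mathbf 1_t)=\sum_{t\in\mathcal C_n}\mu(t)=1.\tag{9}$$

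*Proof of 1.* Suppose that $\alpha\in A(Z)$, and write $J=J_\alpha$ and $U=U_\alpha$. The sequence $(\beta_n)$ is Cauchy for $\|\cdot\|_{\pi,\alpha}$. Otherwise we could choose $n_1\le m_1<n_2\le\cdots$ violating Proposition 5(a).

Like every element of the completed projective tensor product, its limit can be written as $\sum_iz_i^*\otimes x_i$ with $\sum\|z_i^*\|<\infty$ and $x_i\to0$ in $X_\alpha$. For a bounded operator $T$ on $Z$, put
$$\beta(T)=\sum_iz_i^*(TJx_i)=\lim_n\sum_{t\in\mathcal C_n}(V\mathbf 1_t)(TJ\mathbf 1_t).$$
By (9), $\beta(\mathrm{Id})=1$. We show that $\beta$ vanishes on compact operators.

Let $x^*\in X_\alpha^*$. For suitable signs,
$$\sum_{t\in\mathcal C_n}\mu(t)|x^*(\mathbf 1_t)|=x^*(w_n),\qquad w_n=\sum_{t\in\mathcal C_n}\pm\mu(t)\mathbf 1_t\in W_\alpha.$$
Since $\|w_n\|_\infty=1/|\mathcal C_n|$, this tends to $0$ by (5).

If $T$ is compact and $\varepsilon>0$, a finite $\varepsilon$-net $x_1^*,\dots,x_s^*$ of $(TJ)^*B_{Z^*}$ gives
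$$\|TJx\|\le\varepsilon\|x\|+\sum_{i\le s}|x_i^*(x)|\qquad(x\in X_\alpha).$$
Hence
$$|\beta(T)|\le\|U\|\limsup_n\sum_{t\in\mathcal C_n}\mu(t)\|TJ\mathbf 1_t\|\le\varepsilon\|U\|,$$
and so $\beta(T)=0$. Every compact $T$ therefore satisfies
$$1=\beta(\mathrm{Id}-T)\le\Big(\sum_i\|z_i^*\|\Big)\sup_i\|Jx_i-TJx_i\|.$$
The set $\{Jx_i:i\ge1\}\cup\{0\}$ is compact, so $Z$ fails the CAP.

*Proof of 2.* Suppose that $A(Z)$ is uncountable. There are a number $M$ and an uncountable set $A\subset A(Z)$ such that $\|J_\alpha\|,\|U_\alpha\|\le M$ for $\alpha\in A$. Let $\mathcal C$ be the countable set of all cylinders. The points
$$\big(\alpha,(J_\alpha\mathbf 1_t)_{t\in\mathcal C}\big),\qquad\alpha\in A,$$
form an uncountable subset of the separable metrizable space $\{0,1\}^{\mathbb N}\times Z^{\mathcal C}$. This subset has a non-isolated point, indexed by some $\gamma\in A$.

Put $n_1=1$. Given $n_j$, choose $\alpha^j\in A\setminus\{\gamma\}$ that agrees with $\gamma$ in the first $n_j$ coordinates and satisfies
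$$\|J_{\alpha^j}\mathbf 1_t-J_\gamma\mathbf 1_t\|\le\frac1{2M}\qquad(t\in\mathcal C_{n_j}).$$
Let $m_j>n_j$ be the first coordinate at which $\alpha^j$ and $\gamma$ differ, and put $n_{j+1}=m_j+1$.

Apply Proposition 5 with $U=U_\gamma$. Its two parts give $\|\beta_{n_j}\|_{\pi,\alpha^j}\le2\eta_j$. Using (9) for $\gamma$ and the bound $\|V\mathbf 1_t\|\le M\mu(t)$, we obtain
$$\frac12\le\sum_{t\in\mathcal C_{n_j}}(V\mathbf 1_t)(J_{\alpha^j}\mathbf 1_t)\le\|J_{\alpha^j}\|\,\|\beta_{n_j}\|_{\pi,\alpha^j}\le2M\eta_j.$$
This contradicts $\eta_j\to0$. ∎

Theorem B follows from Proposition 3 and Theorem 6. If $X_\alpha$ embeds into $Z$, then $j_\alpha$ factors through its copy in $Z$. So the same two results give assertions 1 and 2 of Theorem A.

For the last assertion of Theorem A, we use Bossard's theorem that the $\ell_1$-index is a coanalytic rank on the class of separable $\ell_1$-free spaces ([B, Theorem 4.4]; see also [D2, Theorem 9]). In particular, the separable spaces $X$ with $I(X)\le\omega^2$ form a Borel class of $\ell_1$-free spaces. This class contains a copy of every $X_\alpha$. Every separable space universal for it therefore contains $\ell_1$. This completes the proof of Theorem A. ∎

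## 7. Proof of Theorem C

We use two classical facts.

* Superreflexivity passes to subspaces, quotients and finite direct sums, and from $X$ to $\ell_p(X)$ for $1<p<\infty$. This follows from Enflo's renorming theorem [E1] and Day's theorem on uniformly convex sums [Da].
* (Gurarii–Gurarii, James; see [J].) If $X$ is superreflexive, there are $1<p<\infty$ and $C\ge1$ such that every finite basic sequence $(h_i)$ in $X$ with basis constant at most $2$ satisfies
$$\Big\|\sum h_i\Big\|\le C\Big(\sum\|h_i\|^p\Big)^{1/p}.\tag{10}$$

Step 1 below is a standard blocking argument; compare [S, Lemma 2.2]. Step 2 uses a push-out, the device of Kisliakov employed in [BP]. Step 4 is a variant of the passage from decompositions to bases in [JRZ] and [P], arranged to preserve superreflexivity.

Let $X$ be separable, superreflexive and infinite-dimensional.

**Step 1: a decomposition of $X$.** We construct increasing finite-dimensional subspaces $E_n$ with dense union, and decreasing closed subspaces $N_n$, such that $X=E_n\oplus N_n$. We start with $E_0=\{0\}$ and $N_0=X$, and require for $n\ge1$ that
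$$\|x\|\le2\|x+y\|\qquad(x\in E_{n-1},\ y\in N_n),\tag{11}$$
$$B_X\subset2B_{E_n}+N_{n-1}.\tag{12}$$

Suppose that $E_{n-1}$ and $N_{n-1}$ are given. Intersect $N_{n-1}$ with the kernels of finitely many norm-one functionals that $2$-norm $E_{n-1}$, and call the result $N$. Since $X/N_{n-1}$ is finite-dimensional, its unit ball lies in the convex hull of the images of finitely many vectors of $2B_X$.

Choose a finite-dimensional $E_n$ with $E_n+N=X$ that contains these vectors, the space $E_{n-1}$, and the $n$-th term of a fixed dense sequence. Let $N_n$ be a closed complement of $E_n\cap N$ in $N$. All the requirements then hold. Denote by $\pi_n$ the projection onto $E_n$ along $N_n$.

**Step 2: a superreflexive superspace.** For $i\ge0$ put
$$H_i=E_{2i+1}\cap N_{2i},\qquad Q_i=N_{2i}/N_{2i+2},$$
and let $q_i:N_{2i}\to Q_i$ be the quotient map. With $p$ as in (10), let $Q=(\bigoplus_iQ_i)_{\ell_p}$. We regard each $Q_i$ as a subspace of $Q$. The space $Q$ is a quotient of a subspace of $\ell_p(X)$, so it is superreflexive.

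By (11), $\|h\|\le2\|q_ih\|$ for $h\in H_i$. Also by (11), nonzero vectors $h_i\in H_i$ form a basic sequence with constant at most $2$. Thus (10) gives, for finite sums,
$$\Big\|\sum h_i\Big\|_X\le2C\Big\|\sum q_ih_i\Big\|_Q.\tag{13}$$

Let $\Gamma\subset X\oplus_1Q$ be the closed span of the vectors $(h,-q_ih)$ with $i\ge0$ and $h\in H_i$. The space
$$Y=(X\oplus_1Q)/\Gamma$$
is superreflexive. By (13),
$$\Big\|x+\sum h_i\Big\|+\Big\|\sum q_ih_i\Big\|\ge\frac{\|x\|}{2C}.$$
Hence $x\mapsto(x,0)+\Gamma$ embeds $X$ into $Y$.

**Step 3: $Y$ has a finite-dimensional decomposition.** For $x\in X$ and $v=(v_j)\in Q$, define
$$\widetilde T_i(x,v)=\Big(\pi_{2i}x,\ \ q_i(x-\pi_{2i}x)+\sum_{j\le i}v_j\Big).$$
This is a bounded projection onto the finite-dimensional space $E_{2i}\oplus Q_0\oplus\dots\oplus Q_i$. These ranges increase and have dense union. If $j>i$, then $x-\pi_{2j}x\in N_{2i+2}=\ker q_i$. It follows that $\widetilde T_i\widetilde T_j=\widetilde T_{\min(i,j)}$ for all $i,j$.

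For $h\in H_j$, the operator $\widetilde T_i$ fixes $(h,-q_jh)$ if $j<i$ and annihilates it if $j\ge i$. So $\widetilde T_i$ leaves $\Gamma$ invariant and induces a finite-rank projection $T_i$ on $Y$.

The induced projections are uniformly bounded. Given $x\in B_X$, use (12) to write $x=u+w$ with $u\in2B_{E_{2i+1}}$ and $w\in N_{2i}$. Then $\|w\|\le3$, and $h=u-\pi_{2i}u$ belongs to $H_i$. Therefore
$$\widetilde T_i(x,0)=(\pi_{2i}u,\ q_ih+q_iw)\equiv(u,\ q_iw)\pmod\Gamma.$$
The last vector has norm at most $5$. Since also $\|\widetilde T_i(0,v)\|\le\|v\|$, we get $\|T_i\|\le5$.

With $T_{-1}=0$, the spaces $Y_i=(T_i-T_{i-1})Y$ thus form a finite-dimensional decomposition of $Y$. We discard any that are zero.

**Step 4: from the decomposition to a basis.** Fix $E=Y_i$. Choose a basis of $E$, scaled so that the $\ell_4$-norm $|x|$ of the coordinates of $x$ satisfies $\|x\|\le|x|$. Choose $m$ so that $m^{-1/4}|x|\le\|x\|$ for all $x\in E$. Let $F_i$ be $E^m$ with the norm
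$$\|(x_1,\dots,x_m)\|=\max\Big\{\Big(\sum_j\|x_j\|^2\Big)^{1/2},\ \Big(\sum_j|x_j|^4\Big)^{1/4}\Big\}.$$
This space embeds isometrically into $\ell_2(Y)\oplus_\infty\ell_4$, which is superreflexive and does not depend on $i$.

Concatenate the $m$ copies of the basis of $E$. A partial sum of the expansion of $(x_1,\dots,x_m)$ has the form $(x_1,\dots,x_{j-1},x_j',0,\dots,0)$, where $\|x_j'\|\le|x_j'|\le|x_j|$. So this basis of $F_i$ has constant at most $2$.

By the choice of $m$, the map $x\mapsto m^{-1/2}(x,\dots,x)$ is an isometry of $E$ onto the diagonal of $F_i$. Averaging over all permutations of the $m$ coordinates gives a norm-one projection onto this diagonal. If $G_i$ is its kernel, then $F_i$ is $3$-isomorphic to $Y_i\oplus_1G_i$.

Finally, consider
$$Y\oplus_1\Big(\bigoplus_iG_i\Big)_{\ell_2}.$$
This space contains $X$. It is superreflexive because it embeds into $Y\oplus_1\ell_2(\ell_2(Y)\oplus_\infty\ell_4)$. The spaces $Y_i\oplus_1G_i$ form a finite-dimensional decomposition of it, and each has a basis with constant at most $6$. Concatenating these bases gives a Schauder basis. ∎

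**A remaining question.** We do not know whether a counterexample as in Theorem A can have index $\omega$, that is, nontrivial type. By Zippin's theorem and [DF], such counterexamples cannot be found among spaces with separable dual.
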